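\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\large\bfseries THE EINSTEIN VACUUM EQUATIONS WITH SEVERAL TIME DIMENSIONS}
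\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We solve the Einstein vacuum equations globally near the pseudo-Euclidean space $\R^{p,q}$, in every indefinite signature with $p+q\ge5$. For $p,q\ge2$ the Cauchy problem is ill-posed, and we replace it by a Feynman condition at infinity. We prove that every decaying solution of the linearized equations in harmonic gauge is tangent to a curve of geodesically complete, asymptotically flat, Ricci-flat metrics, which are smooth if the linear solution is. Conversely, all small vacuum metrics in harmonic gauge arise from the construction, and each is determined by its incoming part. In particular, the Einstein--Hilbert term of the pseudo-Riemannian spectral action has non-flat, non-trapping critical points, including some with holonomy $SO_0(p,q)$. The proof combines a smoothing estimate for the Feynman inverse with a complex extension of the equations and an elliptic argument for the gauge.

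\section{Introduction}

\subsection{Introduction and main results}

On a closed Riemannian manifold of dimension $n$, the residue at $\frac n2-1$ of the spectral zeta density of the Laplacian is a multiple of the scalar curvature \cite{Kastler,KW}. This fact underlies the spectral action principle \cite{CC}. Dang--Wrochna \cite{DW} proved its Lorentzian version on non-trapping scattering spaces, and Sadat Kyaee \cite{SK} extended it to every signature $(p,q)$. In every signature, the residue thus gives the Einstein--Hilbert Lagrangian, whose field equation is
\begin{equation}\label{EE}
\operatorname{Ric}(g)=0 .
\end{equation}

What is known about the solutions of \eqref{EE} depends strongly on the signature. In the Lorentzian case, the solutions near flat space are described by the stability theorem of Christodoulou--Klainerman \cite{CK} and its successors \cite{LR,CCL}, which rest on the Cauchy problem. For $p,q\ge2$ the equation is ultrahyperbolic. There is no spacelike hypersurface and no positive energy on a slice, and the Cauchy problem is ill-posed even for the linear equation. Craig--Weinstein \cite{CW} recovered existence and uniqueness for the flat scalar equation by imposing a non-local constraint. To our knowledge, there has been no general global existence or uniqueness theory for \eqref{EE} in these signatures.

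We give such a theory near flat space when $n=p+q\ge5$. Let $\eta$ be the flat metric of signature $(p,q)$ on $\R^n$ and $\Box=\eta^{\mu\nu}\p_\mu\p_\nu$. We describe a metric $g$ close to $\eta$ by the symmetric tensor $h$ given by
\[
|\det g|^{1/2}g^{\mu\nu}=\eta^{\mu\nu}+h^{\mu\nu}.
\]
Since $n\neq2$, $h$ determines $g$. The \emph{harmonic gauge} is the condition $\dv h=0$, where $(\dv h)^\beta=\p_\alpha h^{\alpha\beta}$. In this gauge the linearization of \eqref{EE} is
\begin{equation}\label{lin}
\Box v_0=0,\qquad \dv v_0=0 .
\end{equation}
We use weighted norms $X^N$ that control $N$ derivatives along translations, rotations, boosts and dilations; see Definition \ref{defX}. Let $\cD^N$ be the space of complex symmetric solutions $v_0\in X^N$ of \eqref{lin}. It contains the superpositions of transverse plane waves with Schwartz amplitudes; see Section \ref{sechol}. Finally, $G=(\Box+i0)^{-1}$ is the flat Feynman inverse. We call the free wave $h-G\Box h$ the \emph{incoming part} of $h$.

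\begin{theorem}[cf.\ Theorems \ref{thmfix}, \ref{thmein}, \ref{thmsmooth} and Proposition \ref{propconv}]\label{main}
Let $p,q\ge1$, $n=p+q\ge5$ and $0<\delta\le\frac16$. For every sufficiently large $N$ there are $\eps,C>0$ such that the following statements hold.
\begin{enumerate}
\item \emph{Existence.} To every $v_0\in\cD^{N+1}$ with $\|v_0\|_{X^{N+1}}\le\eps$ there corresponds a real Ricci-flat metric $g$ of signature $(p,q)$ on $\R^n$, in harmonic gauge, with
\[
\|h-\re v_0\|_{X^N}\le C\|v_0\|^2_{X^{N+1}},\qquad |h|+|\p h|\le C\eps\,\la x\ra^{-\frac{n-2}2+\delta}.
\]
The map $v_0\mapsto h$ is Lipschitz from the $X^1$ norm to the $X^0$ norm.
\item \emph{Smoothness.} If in addition $v_0\in X^k$ for all $k$, then $g$ is smooth.
\item \emph{Uniqueness.} Two Ricci-flat metrics in harmonic gauge with $\|h\|_{X^N},\|\tilde h\|_{X^N}\le\eps$ are equal if they have the same incoming part.
\item \emph{Completeness of the construction.} Every Ricci-flat metric in harmonic gauge with $\|h\|_{X^{N+2}}\le\eps/C$ is obtained in (1), with $v_0$ equal to its incoming part.
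\end{enumerate}
\end{theorem}

Applying (1) to $sv_0$, with $v_0$ real and $s$ small, shows that every real solution of \eqref{lin} in $\cD^{N+1}$ is tangent to a curve of exact solutions. Thus $\R^{p,q}$ is linearization stable in this class, however many time dimensions it has. As an application, we obtain the following geometric and spectral properties.

\begin{theorem}[cf.\ Propositions \ref{propgeo}, \ref{propesa} and \ref{prophol}]\label{main2}
For $\eps$ small enough, the metrics in Theorem \ref{main}(1) are geodesically complete. Their non-constant geodesics are injective and escape to infinity in both directions. Their wave operators are essentially self-adjoint on $C_c^\infty(\R^n)$. In every indefinite signature with $n\ge5$, some of these metrics are smooth and have holonomy group $SO_0(p,q)$.
\end{theorem}

The theorems do not cover signature $(2,2)$; see Remark \ref{rem4}.

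\subsection{Main ideas of the proof}

For $p,q\ge2$ the characteristic set of $\Box$ is connected. The only distinguished parametrices \cite{DH} are therefore the Feynman and anti-Feynman ones. Using them for \eqref{EE} raises three difficulties.

The first is that the equation is quasilinear. We need a Feynman inverse for the operator $P_h=|\det g|^{1/2}\Box_g$ of the unknown metric. Because $h$ contains radiation, its derivatives decay no faster than $h$ itself, and $g$ is not a scattering metric. We use a stationary form of Doi's smoothing estimate, which needs only integrable decay of the coefficients. It controls the highest derivatives, and everything of lower order is estimated with the flat inverse.

The second is that the Feynman inverse is not real. Iterating it directly would produce complex metrics, for which the smoothing estimate is not available. We instead solve for a complex tensor $v$ and define the metric by $h=\re v$:
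\begin{equation}\label{scheme}
P_hv=\cF(v),\qquad v-G\Box v=v_0 .
\end{equation}
The principal part of this system is real and scalar. The tensor $\im v$ is auxiliary, and we are free to choose its equation.

The third is the gauge. There is no Cauchy surface from which to propagate the harmonic condition. We build the Euclidean projection $\Pi$ onto divergence-free tensors into $\cF$, much as one does for an incompressible fluid. Then $\dv v$ solves a homogeneous Feynman problem, so it vanishes. The price is that \eqref{scheme} only gives $\Pi\cE=0$, where $\cE$ is the Einstein tensor density. However, this equation and the Bianchi identity together form an elliptic system for $\cE$, which forces $\cE=0$.

We use the remaining freedom in the equation for $\im v$ to make its differentiated form complex-linear at top order. This gives smooth solutions under a smallness assumption of fixed finite order.

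\subsection{Related work and context}

Global Feynman inverses for the massless wave equation were constructed by Gell-Redman--Haber--Vasy \cite{GHV}, who also solved \emph{semilinear} Feynman problems in Lorentzian signature. This is the closest earlier work; see also \cite{GHSZ} for the nonlinear Helmholtz equation. Molodyk--Vasy \cite{MV} treat the linear massive problem on radiative Lorentzian backgrounds. Essential self-adjointness for non-trapping metrics with symbolic asymptotics is due to Vasy \cite{Vasy} and Nakamura--Taira \cite{NT}. In Lorentzian signature the existence of small vacuum spacetimes is known \cite{CK,LR,CCL}, and Theorem \ref{main} only gives another way to construct them.

In higher signature there are many Ricci-flat metrics with special structure, such as invariant metrics on nilpotent groups \cite{CR} and explicit ambient metrics \cite{ALN}. In signature $(2,2)$, twistor methods describe the global \emph{self-dual} solutions \cite{LM,Mason}. Our construction assumes no symmetry, self-duality or analyticity.

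Several of our tools are adaptations of known ones. The one-dimensional argument in Proposition \ref{propflat} is that of Kenig--Ponce--Vega \cite{KPV}, and the low-frequency bound there is related to the estimates of Kato--Yajima \cite{KY}. The conjugation in Proposition \ref{propdoi} is due to Doi \cite{Doi}; see \cite{KPRV} for its use in ultrahyperbolic Schr\"odinger equations. The vector field method is Klainerman's \cite{Kl}. Formula \eqref{Nalt} is an elementary substitute for Bony's paralinearization \cite{Bony}.

\subsection{Structure of the paper}

Section \ref{secsetup} introduces the function spaces and the flat Feynman inverse. Sections \ref{secdoi} and \ref{secinv} invert the perturbed operator. Sections \ref{secred}--\ref{secconv} prove Theorem \ref{main}, and Section \ref{secapp} proves Theorem \ref{main2}.

\section{Function spaces and analytic setup}\label{secsetup}

Write $x=(x',x'')\in\R^p\times\R^q$ and $Q(x)=|x'|^2-|x''|^2$. Indices are raised and lowered with $\eta$. Absolute values, $\la x\ra=(1+|x|^2)^{1/2}$ and the Laplacian $\Delta$ are Euclidean, and $D=-i\p$. We fix $0<\delta\le\frac16$ and put
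\[
\sigma=\tfrac12+\delta,\qquad \gamma=\tfrac{1-\delta}2,\qquad r=\la x\ra,\qquad d=1+\big||x'|-|x''|\big|,\qquad \omega=r^\sigma d^\gamma .
\]
Implicit constants may depend on $n$, $\delta$ and $N$. Tensors are treated componentwise.

\subsection{Weighted spaces}

Let $H^{s,\ell}$ be the space with norm $\|u\|_{s,\ell}=\|r^\ell\la D\ra^su\|_{L^2}$. We write $Z$ for any of the vector fields
\[
\p_\mu,\qquad \Omega_{\mu\nu}=x_\mu\p_\nu-x_\nu\p_\mu,\qquad S=x^\mu\p_\mu,
\]
and $Z^I$ for a product of $|I|$ of them. Each $[Z,\p_\mu]$ is a constant linear combination of the $\p_\nu$.

\begin{definition}\label{defX}
Set
\[
\|u\|_X=\|r^{-\sigma}\p u\|_{L^2}+\|\omega^{-1}u\|_{L^2},\qquad \|f\|_Y=\|\omega f\|_{L^2}.
\]
The spaces $X^N$ and $Y^N$ have norms $\sum_{|I|\le N}\|Z^Iu\|_X$ and $\sum_{|I|\le N}\|Z^If\|_Y$.
\end{definition}

These spaces are reflexive. Cutting off at large radius and mollifying shows that $C_c^\infty$ is dense in them. Let $\cM$ be the class of Fourier multipliers $m(D)$ with $|\p^\alpha m(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$ and all $\xi\ne0$.

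\begin{lemma}\label{lemw}
Let $a\ge0$, $0\le b<\frac12$ and $a+b<\frac n2$. For every cube $\cQ$ with side $t\ge1$ and center $y$,
\begin{equation}\label{A1}
\frac1{|\cQ|}\int_\cQ r^{-2a}d^{-2b}\,dx\lesssim (t+r(y))^{-2a}(t+d(y))^{-2b}.
\end{equation}
Every operator in $\cM$ is bounded on $Y^N$ and on $H^{s,\pm\sigma}$.
\end{lemma}

\begin{proof}
Fix $j\le p$ and consider the set where $|x^j|=\max_{i\le p}|x^i|$. It meets each line in the $x^j$ direction in two half-lines. On each of them $|x'|-|x''|$ is monotone, with slope at least $p^{-1/2}$ in absolute value. Hence $|\{x\in\cQ:d(x)\le s\}|\lesssim st^{n-1}$. Since $2b<1$ and $d$ is Lipschitz, this proves \eqref{A1} for $a=0$. It also proves \eqref{A1} when $r(y)\gg t$, because $r$ is then comparable to $r(y)$ on $\cQ$. Otherwise $\cQ\subset\{r\lesssim t\}$, and we sum the bounds $\int_{r\sim\rho}r^{-2a}d^{-2b}\lesssim\rho^{n-2a-2b}$ over dyadic $\rho\lesssim t$.

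By \eqref{A1}, $r^{-2a}d^{-2b}$ is an $A_1$ weight, so it and its reciprocal are $A_2$ weights. Operators in $\cM$ are bounded on $L^2$ with any $A_2$ weight \cite{KWh}. Finally, they commute with $\la D\ra$, and $[Z,\cM]\subset\cM$.
\end{proof}

\begin{lemma}\label{lempt}
We have $d\,|\p u|\lesssim\sum_Z|Zu|$. For $|I|\le N-n-1$,
\begin{equation}\label{pt}
|Z^Iu|+d\,|\p Z^Iu|\lesssim r^{-\frac{n-2}2+\delta}\|u\|_{X^N}\le r^{-2\sigma}\|u\|_{X^N}.
\end{equation}
\end{lemma}

\begin{proof}
The first statement follows from the identity $Q(x)\p_\nu=x_\nu S+x^\mu\Omega_{\mu\nu}$. For the second, we first show that
\begin{equation}\label{KS}
|u(x)|\lesssim r^{-\frac{n-1}2}d^{-\frac12}\,\omega\,\|u\|_{X^n}.
\end{equation}
For bounded $x$ this is the Sobolev inequality. Outside a conic neighborhood of $\{Q=0\}$, the identity above lets us rescale the Sobolev inequality to a ball of radius $c|x|$.

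Near the cone, use the coordinates $\varrho=|x'|+|x''|$, $s=|x'|-|x''|$, $\theta'=x'/|x'|$ and $\theta''=x''/|x''|$. We have
\[
S=\varrho\p_\varrho+s\p_s,\qquad \sum_{i\le p<j}\theta'_i\theta''_j\,\Omega_{ij}=\varrho\p_\varrho-s\p_s .
\]
Thus $\varrho\p_\varrho$, $s\p_s$, $\p_s$ and the angular derivatives are combinations of the $Z$, with coefficients smooth in $(\theta',\theta'')$. Apply the Sobolev inequality on the set where $\log\varrho$ differs by at most $c$, and $s$ by at most $c\,d(x)$, from their values at $x$. This set has volume comparable to $r^{n-1}d$, and $\omega$ is comparable to $\omega(x)$ on it. This proves \eqref{KS}.

Since $\gamma<\frac12$, the first inequality in \eqref{pt} follows. The second holds because $n\ge5$ and $\delta\le\frac16$.
\end{proof}

Put $\vartheta=r^{-2\sigma}d^{-1}$. Since $\omega\vartheta\le\omega^{-1}\le r^{-\sigma}$, we have
\begin{equation}\label{theta}
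\|\vartheta u\|_Y+\|\vartheta\,\p u\|_Y\lesssim\|u\|_X .
\end{equation}

\begin{lemma}\label{lemprod}
Let $N\ge2n+3$, let $\|h\|_{X^N}\le1$, and let $c$ be a smooth function.
\begin{enumerate}
\item If $I_1,\dots,I_l,J,L$ each have length at most $N$, and total length at most $N+1$, then
\[
\big\|c(h)\,Z^{I_1}h\cdots Z^{I_l}h\;\p Z^Ja\;\p Z^Lb\big\|_Y\lesssim\|a\|_{X^N}\|b\|_{X^N}.
\]
\item If $|J|+|L|\le N$ and $N'=\max(N,|L|+1)$, then
$\|\p(Z^Ja\,\p Z^Lb)\|_Y\lesssim\|a\|_{X^N}\|b\|_{X^{N'}}$.
\item The norm $\|\p(a\,\p b)\|_Y$ is bounded by a constant times either of $\|a\|_X\|b\|_{X^N}$ and $\|a\|_{X^N}\|b\|_{X^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), at most one length exceeds $N-n-1$. Estimate all factors except one of greatest length by \eqref{pt}. At least one of $\p Z^Ja$ and $\p Z^Lb$ is among these, and it supplies a factor $\vartheta$. Then apply \eqref{theta}.

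In (2), only $Z^Ja\,\p^2Z^Lb$ is not covered by (1). If $|J|\le N-n-1$, it is bounded by a constant times $\|a\|_{X^N}\vartheta\sum_Z|Z\p Z^Lb|$. Otherwise $|L|\le n$, so $|\p^2Z^Lb|\lesssim\vartheta\|b\|_{X^N}$. In both cases \eqref{theta} applies. The same two bounds prove (3).
\end{proof}

\subsection{The flat Feynman inverse}

For $\tau>0$, the multiplier $G_\tau=(\Box+i\tau)^{-1}$ is bounded on each $H^{s,0}$. Fix an even $\chi\in C_c^\infty(\R^n)$ that equals $1$ near $0$.

\begin{proposition}\label{propflat}
As $\tau\to0^+$, $G_\tau$ converges strongly to an operator $G:H^{s,\sigma}\to H^{s,-3/2}$, and $\p G_\tau\to\p G$ strongly as operators $H^{s,\sigma}\to H^{s,-\sigma}$. The operator $G$ commutes with derivatives and satisfies $\Box G=1$. Moreover, $G:Y^N\to X^N$ is bounded for every $N\ge0$.
\end{proposition}

\begin{proof}
We may take $s=0$. After a Fourier transform in all variables except $x^j$, the operator $\p_jG_\tau$ is convolution in $x^j$ with $\pm\frac12\operatorname{sgn}(x^j)e^{-\sqrt\zeta|x^j|}$, where $\re\sqrt\zeta>0$. Hence
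\[
\|\p_jG_\tau f\|_{L^\infty_{x^j}L^2}\le\tfrac12\|f\|_{L^1_{x^j}L^2}.
\]
Since $\sigma>\frac12$, the Cauchy--Schwarz inequality gives, for all $\lambda>0$,
\begin{equation}\label{AH}
\|\la\lambda x\ra^{-\sigma}\p G_\tau f\|_{L^2}\lesssim\lambda^{-1}\|\la\lambda x\ra^\sigma f\|_{L^2}.
\end{equation}
The kernels converge boundedly as $\tau\to0^+$, so $\p G_\tau$ converges strongly. The high-frequency part $(1-\chi(D))G_\tau$ is a sum of multipliers of order $-1$ composed with the $\p_jG_\tau$. It is therefore bounded and strongly convergent from $H^{0,\sigma}$ to $H^{0,-\sigma}$.

For the low frequencies, let $0<\lambda\le1$, and let $T_\lambda$ be convolution with $\lambda^nk(\lambda x)$ for a Schwartz function $k$. Let $(a,b)$ be as in Lemma \ref{lemw}, with $a\ge\sigma$. Tile $\R^n$ by cubes $\cQ$ of side $\lambda^{-1}$. If $y$ is the center of $\cQ$, then
\[
\sup_\cQ|T_\lambda f|^2\lesssim\lambda^n\!\int\la\lambda(z-y)\ra^{-2n}|f(z)|^2dz,\qquad
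\int_\cQ r^{-2a}d^{-2b}\lesssim\lambda^{2a+2b-n}\la\lambda y\ra^{-2\sigma}.
\]
Summing over the cubes gives
\begin{equation}\label{Tl}
\|r^{-a}d^{-b}T_\lambda f\|_{L^2}\lesssim\lambda^{a+b}\|\la\lambda x\ra^{-\sigma}f\|_{L^2}.
\end{equation}
Decompose $\chi(D)=\sum_\lambda\Delta_\lambda$ over dyadic $\lambda\le1$, with $\Delta_\lambda$ localizing to $|\xi|\sim\lambda$. We can write $\Delta_\lambda G_\tau=\lambda^{-1}\sum_jT^j_\lambda\,\p_jG_\tau\,T'_\lambda$, with $T^j_\lambda$ and $T'_\lambda$ of the type above. Now \eqref{AH}, \eqref{Tl} and the dual of \eqref{Tl} yield
\[
\|r^{-a}d^{-b}\Delta_\lambda G_\tau f\|_{L^2}\lesssim\lambda^{a+b+a'+b'-2}\|r^{a'}d^{b'}f\|_{L^2}.
\]
The exponent equals $\delta$ for $(a,b,a',b')=(\frac32,0,\sigma,0)$ and for $(\sigma,\gamma,\sigma,\gamma)$. The dyadic sum therefore converges uniformly in $\tau$. This proves the convergence statements and the bound $G:Y\to X$.

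Finally, $G$ commutes with translations and with $O(p,q)$, and it is homogeneous of degree $2$ under dilations. For $f\in C_c^\infty$ it follows that
\begin{equation}\label{comm}
ZGf=G\hat Zf,\qquad\text{where $\hat S=S+2$, and $\hat Z=Z$ for $Z\ne S$.}
\end{equation}
By density, $G:Y^N\to X^N$ is bounded.
\end{proof}

\section{The Feynman problem for the Einstein equations}

For a real symmetric tensor $a$, set
\[
A_a=\p_\mu a^{\mu\nu}\p_\nu,\qquad P_a=\Box+A_a .
\]
For any matrix-valued function $b$, put $[b]_k=\sum_{|\alpha|\le k}\sup r^{2\sigma}|\p^\alpha b|$.

\subsection{A smoothing estimate}\label{secdoi}

Let $S^m_\ell$ be the class of symbols satisfying $|\p_x^\alpha\p_\xi^\beta b|\le C_{\alpha\beta}r^{-\ell}\la\xi\ra^{m-|\beta|}$. We use the standard calculus for these classes \cite[Ch.~18]{Hor}, with left quantization. Operators in $\Op S^m_\ell$ map $H^{s,t}$ to $H^{s-m,t+\ell}$. Both indices add under composition, and each term of the symbol expansion gains one order in $\xi$. Each bound in the calculus involves finitely many seminorms.

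Let $\varphi$ be a function of $r$ with $d\varphi/dr=2-r^{-2\delta}$, and write $\varphi_{\mu\nu}=\p_\mu\p_\nu\varphi$. The Euclidean Hessian of $r$ is $r^{-1}(1-dr\otimes dr)$. Hence
\begin{equation}\label{convex}
|\nabla\varphi|\le2,\qquad
(\varphi_{\mu\nu})\ge2\delta r^{-2\sigma}dr\otimes dr+r^{-1}(1-dr\otimes dr)\ge2\delta r^{-2\sigma}.
\end{equation}

\begin{proposition}\label{propdoi}
There are $k_0\in\mathbb N$ and $\eps_0>0$ with the following property. Let $[a]_{k_0}\le\eps_0$. Let $\cB=\sum_lm_l(D)b_l$ be a finite sum, where the $m_l\in S^1_0$ are Fourier multipliers and the $b_l$ are matrices with $[b_l]_{k_0}<\infty$. Suppose that a vector-valued $U\in H^{-1,-\sigma}$ satisfies
\[
(P_a+\cB+i\tau)U=f\in H^{-1,\sigma},
\]
and that one of the following holds:
\begin{enumerate}
\item[(i)] $\tau=0$, and each component of $U$ has the form $\p_jG\phi$ with $\phi\in H^{-2,\sigma}$;
\item[(ii)] $\tau>0$, and $U\in H^{-1,0}$.
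\end{enumerate}
Then $U\in H^{0,-\sigma}$ and
\[
\|U\|_{0,-\sigma}\le C\big(\|f\|_{-1,\sigma}+\|U\|_{-1,-\sigma}\big).
\]
The constant $C$ depends on bounds for $\cB$, but $\cB$ need not be small.
\end{proposition}

\begin{proof}
We apply the symbolic calculus a fixed number of times. The argument therefore uses only a fixed number of derivatives of $a$ and $b_l$, and this defines $k_0$.

\emph{An a priori estimate.} Let $\cB'$ lie in a bounded subset of $\Op S^1_{2\sigma}$. Let $\tau\ge0$ and $u\in H^{2,0}$, and suppose that $F=(P_a+\cB'+i\tau)u\in H^{0,\sigma}$. We claim that, uniformly in $\tau$,
\begin{equation}\label{apriori}
\|u\|_{1,-\sigma}\le C\big(\|F\|_{0,\sigma}+\|u\|_{0,-\sigma}\big).
\end{equation}
For a constant $M\geq 1$ to be chosen, put
\[
\mathsf t=\frac{\xi^\mu\p_\mu\varphi}{\la\xi\ra},\qquad
\mathsf q=\frac{\varphi_{\mu\nu}\xi^\mu\xi^\nu}{\la\xi\ra},\qquad
E=\Op(e^{-M\mathsf t}).
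\]
The operator $E$ is scalar and elliptic of order $0$. Each $x$-derivative of $\mathsf t$ gains a factor $r^{-1}$, and $\xi^\mu\p_{x^\mu}\mathsf t=\mathsf q$. Since $2\sigma\le2$, the following identities hold modulo $\Op S^0_{2\sigma}$:
\[
E\Box\equiv(\Box+2iM\Op(\mathsf q))E,\qquad EA_a\equiv(A_a+M\cB_1)E,\qquad E\cB'\equiv\cB'E .
\]
Here the symbol of $\cB_1$ is a constant multiple of the Poisson bracket $\{\mathsf t,a^{\mu\nu}\xi_\mu\xi_\nu\}$. It is independent of $M$, and $\cB_1:H^{1,-\sigma}\to H^{0,\sigma}$ has norm $O(\eps_0)$. Thus $y=Eu$ satisfies
\[
\big(P_a+i\tau+2iM\Op(\mathsf q)+M\cB_1+\cB'\big)y=EF+Ru,\qquad R\in\Op S^0_{2\sigma}.
\]

Pair this equation with $\Lambda y$, where $\Lambda=\la D\ra$, and take imaginary parts. The operator $\Box$ contributes nothing, and $i\tau$ contributes a non-negative term. Since $A_a$ is symmetric,
\[
|\im\la A_ay,\Lambda y\ra|=\tfrac12|\la[\Lambda,A_a]y,y\ra|\lesssim\eps_0\|y\|^2_{1,-\sigma}.
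\]
Also $\Lambda\Op(\mathsf q)=D^\mu\varphi_{\mu\nu}D^\nu$ modulo $\Op S^1_2$. By \eqref{convex},
\[
\re\la\Op(\mathsf q)y,\Lambda y\ra\ge2\delta\|\p y\|^2_{0,-\sigma}-C\|y\|_{1,-\sigma}\|y\|_{0,-\sigma}.
\]
Combining these bounds gives
\[
\big(4\delta M-C_0\eps_0(1+M)-C_1\big)\|\p y\|^2_{0,-\sigma}\le C_M\big(\|F\|_{0,\sigma}+\|u\|_{0,-\sigma}\big)\|y\|_{1,-\sigma}.
\]
Here $C_0$ is independent of $\cB'$, and neither $C_0$ nor $C_1$ depends on $M$. Fix $\eps_0$ with $C_0\eps_0\le\delta$, and then take $M$ large. Ellipticity of $E$ gives $\|u\|_{1,-\sigma}\lesssim_M\|y\|_{1,-\sigma}+\|u\|_{0,-\sigma}$, and \eqref{apriori} follows.

\emph{Regularization.} For $0<\kappa\le1$, put $\Lambda_\kappa=\la D\ra^{-1}\la\kappa D\ra^{-4}$. Then
\[
\Lambda_\kappa(P_a+\cB)\Lambda_\kappa^{-1}=P_a+\cB_\kappa,
\]
with $\cB_\kappa$ bounded in $\Op S^1_{2\sigma}$ uniformly in $\kappa$. Let $u=\Lambda_\kappa U$. In case (ii), $u\in H^{4,0}$, so \eqref{apriori} holds for $u$ with $F=\Lambda_\kappa f$.

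In case (i), the components of $u$ are $\p_jG\Lambda_\kappa\phi$, with $\Lambda_\kappa\phi\in H^{3,\sigma}$. Define $u_s\in H^{2,0}$ by replacing $G$ with $G_s$. By Proposition \ref{propflat}, $u_s\to u$ in $H^{3,-\sigma}$ as $s\to0^+$. Since $(\Box+is)u_s=\Box u$,
\[
(P_a+\cB_\kappa+is)u_s=\Lambda_\kappa f+(A_a+\cB_\kappa)(u_s-u)\longrightarrow\Lambda_\kappa f\quad\text{in }H^{0,\sigma}.
\]
So \eqref{apriori} again holds for $u$ with $F=\Lambda_\kappa f$. Letting $\kappa\to0$ proves the proposition.
\end{proof}

\subsection{The Feynman inverse of the perturbed operator}\label{secinv}

\begin{proposition}\label{propinv}
If $[a]_{k_0+1}$ is small enough, then for every $f\in H^{0,\sigma}$ the equation
\begin{equation}\label{LS}
u=G(f-A_au)
\end{equation}
has exactly one solution with $\p u\in H^{-1,-\sigma}$. We denote it by $P_a^{-1}f$. It satisfies
\[
P_au=f,\qquad\|\p u\|_{0,-\sigma}\lesssim\|f\|_{0,\sigma},\qquad\|u\|_X\lesssim\|f\|_Y .
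\]
\end{proposition}

\begin{proof}
Let $u$ be such a solution and put $U=\p u$. Then $f-A_au\in H^{-2,\sigma}$, and
\[
P_aU_j+\p_\mu(\p_ja^{\mu\nu}U_\nu)=\p_jf .
\]
Proposition \ref{propdoi}(i) shows that $U\in H^{0,-\sigma}$ and
$\|U\|_{0,-\sigma}\lesssim\|f\|_{0,\sigma}+\|U\|_{-1,-\sigma}$. By Proposition \ref{propflat},
\[
\|U\|_{-1,-\sigma}\lesssim\|f-A_au\|_{-1,\sigma}\lesssim\|f\|_{0,\sigma}+[a]_0\|U\|_{0,-\sigma}.
\]
Absorbing the last term gives the bound on $\p u$. With \eqref{LS}, this also gives uniqueness. The bound in $X$ follows by applying Proposition \ref{propflat} to $u=Gf-\p_\mu G(a^{\mu\nu}\p_\nu u)$.

For existence, note that $u=G\phi$ solves \eqref{LS} with $f=\phi+A_aG\phi$ whenever $\phi\in C_c^\infty$. By the bound just proved, it suffices to show that these $f$ are dense in $H^{0,\sigma}$. Suppose that $\psi\in H^{0,-\sigma}$ annihilates them under the bilinear pairing. Both $G$ and $A_a$ are symmetric for this pairing, so $\psi=-GA_a\psi$. Since $\p\psi\in H^{-1,-\sigma}$, uniqueness gives $\psi=0$.
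\end{proof}

From now on, $N\ge k_0+2n+3$. By \eqref{pt}, $[a]_{k_0+1}\lesssim\|a\|_{X^N}$.

\begin{proposition}\label{propZ}
If $\|a\|_{X^N}$ is small enough, then $\|P_a^{-1}f\|_{X^N}\lesssim\|f\|_{Y^N}$.
\end{proposition}

\begin{proof}
First let $a,f\in C_c^\infty$ and $u=P_a^{-1}f$. We show by induction that $\p u\in H^{m,-\sigma}$ for all $m\ge0$. Assume this for some $m$, and put $U=(\p^\alpha u)_{|\alpha|=m+2}$. The Leibniz rule gives $(P_a+\cB)U\in H^{-1,\sigma}$, with $\cB$ as in Proposition \ref{propdoi}. Condition (i) holds because $f-A_au\in H^{m-1,\sigma}$. Hence $U\in H^{0,-\sigma}$, which completes the induction. It follows that $f-A_au\in C_c^\infty$, so $u\in X^k$ for all $k$.

By \eqref{comm},
\[
Z^Iu=P_a^{-1}\big(\hat Z^If-C_I\big),\qquad C_I=\hat Z^IA_au-A_aZ^Iu .
\]
The term $C_I$ is a linear combination of expressions $\p(Z^Ja\,\p Z^Lu)$ with $|J|+|L|\le|I|$ and $|L|<|I|$. Proposition \ref{propinv} and Lemma \ref{lemprod}(2) give
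\[
\|u\|_{X^N}\lesssim\|f\|_{Y^N}+\|a\|_{X^N}\|u\|_{X^N},
\]
and the last term can be absorbed.

In general, approximate $a$ in $X^N$ and $f$ in $Y^N$ by $a_k,f_k\in C_c^\infty$. A subsequence of the solutions $u_k$ converges weakly in $X^N$, say to $u$. Since $[a_k-a]_0\to0$, we have $a_k\p u_k\rightharpoonup a\p u$ in $H^{0,\sigma}$. Therefore $u$ solves \eqref{LS}, and it satisfies the same bound.
\end{proof}

\subsection{The reduced equation}\label{secred}

Let $\cE^{\alpha\beta}=2|\det g|\,(R^{\alpha\beta}-\frac12R_g\,g^{\alpha\beta})$. In harmonic coordinates, $R^{\alpha\beta}$ equals $\frac12g^{\mu\nu}\p_\mu\p_\nu g^{\alpha\beta}$ plus a quadratic form in $\p g$. Moreover,
\[
\p h^{\alpha\beta}=|\det g|^{1/2}\big(\p g^{\alpha\beta}-\tfrac12g^{\alpha\beta}g_{\mu\nu}\,\p g^{\mu\nu}\big).
\]
These two facts give the classical identity
\begin{equation}\label{reduced}
\cE=P_hh+\mathsf B,\qquad\mathsf B=B(h)(\p h,\p h),\qquad\text{whenever }\dv h=0 .
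\end{equation}
Here $B(h)$ is a real symmetric bilinear map that depends smoothly on $h$ near $0$. We extend it complex-bilinearly.

For $\xi\ne0$, the symbol $\mathsf d(\xi):e\mapsto i\xi_\alpha e^{\alpha\beta}$ of $\dv$ is surjective on symmetric tensors. Using Euclidean adjoints, define
\[
K(\xi)=\mathsf d(\xi)^*\big(\mathsf d(\xi)\mathsf d(\xi)^*\big)^{-1},\qquad\Pi=1-K\dv .
\]
The multiplier $K$ is homogeneous of degree $-1$ and preserves real functions. We have $\dv K=1$, $\dv\Pi=0$ and $\Pi^2=\Pi$. Both $\Pi$ and $K\p_\mu$ have entries in $\cM$.

Let $v=h+iw$ be a complex symmetric tensor, with $h$ and $w$ real. Put $T_j=-\p_j(1-\Delta)^{-1}$ and define
\begin{align}
\cN(v)&=\mathsf B+2i\sum_jT_j\big[B(h)(\p h,\p\p_jw)\big],\label{Ndef}\\
\cF(v)&=K[\dv,A_h]v-\Pi\cN(v).\label{Fdef}
\end{align}
The commutator in \eqref{Fdef} is
\begin{equation}\label{divcomm}
([\dv,A_h]v)^\beta=\p_\mu\big(\p_\alpha h^{\mu\nu}\,\p_\nu v^{\alpha\beta}\big).
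\end{equation}
Note that $\re\cN(v)=\mathsf B$. The imaginary part of $\cN$ is chosen for the following reason. We have $\sum_jT_j\p_j=1-(1-\Delta)^{-1}$ and $\p_j\mathsf B=2B(h)(\p h,\p\p_jh)+\mathsf B_j$, where $\mathsf B_j$ is cubic in $\p h$. Hence
\begin{equation}\label{Nalt}
\cN(v)=(1-\Delta)^{-1}\mathsf B+\sum_jT_j\mathsf B_j+2\sum_jT_j\big[B(h)(\p h,\p\p_jv)\big].
\end{equation}
The term of highest order in \eqref{Nalt} is complex-linear in $\p^2v$. This is used only in Section \ref{secsmooth}.

\begin{lemma}\label{lemF}
For $v$ and $\tilde v$ small in $X^N$,
\[
\|\cF(v)\|_{Y^N}\lesssim\|v\|^2_{X^N},\qquad
\|\cF(v)-\cF(\tilde v)\|_Y\lesssim\big(\|v\|_{X^N}+\|\tilde v\|_{X^N}\big)\|v-\tilde v\|_X .
\]
\end{lemma}

\begin{proof}
By \eqref{divcomm}, the terms $K[\dv,A_h]v$ and $\Pi\mathsf B$ are multipliers in $\cM$ applied to expressions $c(h)\,\p h\,\p v$ or $c(h)\,\p h\,\p h$. Their $Y^N$ bounds follow from Lemmas \ref{lemw} and \ref{lemprod}(1).

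Consider the sum in \eqref{Ndef}. The operator $T_j$ and its iterated commutators with the $Z$ are multipliers $m(D)$ such that $m(D)$ and $\p m(D)$ lie in $\cM$. After applying at most $N$ vector fields, we obtain such multipliers acting on products covered by Lemma \ref{lemprod}(1), with one exception. The exception is $c(h)\,\p h\,\p^2Z^Lw$ with $|L|=N$. We write it as
\[
\p\big(c(h)\,\p h\,\p Z^Lw\big)-\p\big(c(h)\,\p h\big)\,\p Z^Lw ,
\]
and absorb the outer derivative into the multiplier. Lemma \ref{lemprod}(1) then applies.

For the difference, replace one factor at a time. Treat the term containing $\p^2(w-\tilde w)$ by the same identity, with $L$ empty. By \eqref{pt}, each resulting product is bounded by a constant times
\[
\big(\|v\|_{X^N}+\|\tilde v\|_{X^N}\big)\,\vartheta\,\big(|v-\tilde v|+|\p(v-\tilde v)|\big).
\]
The claim follows from \eqref{theta}.
\end{proof}

\subsection{Existence and the gauge condition}

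We solve \eqref{scheme} in the form
\begin{equation}\label{fp}
v=v_0+G\big(\cF(v)-A_hv\big),\qquad h=\re v .
\end{equation}

\begin{theorem}\label{thmfix}
There is $\eps_1>0$ such that, for any $v_0$, equation \eqref{fp} has at most one solution with $\|v\|_{X^N}\le\eps_1$. If $\|v_0\|_{X^{N+1}}\le\eps_1/2$, such a solution exists, and
\[
\|v-v_0\|_{X^N}\lesssim\|v_0\|^2_{X^{N+1}}.
\]
For two such data, $\|v-\tilde v\|_X\lesssim\|v_0-\tilde v_0\|_{X^1}$.
\end{theorem}

\begin{proof}
Let $v$ and $\tilde v$ be small solutions with the same $v_0$. Then
\[
v-\tilde v=P_h^{-1}\big(\cF(v)-\cF(\tilde v)-A_{h-\tilde h}\tilde v\big).
\]
Proposition \ref{propinv}, Lemma \ref{lemF} and Lemma \ref{lemprod}(3) give $\|v-\tilde v\|_X\lesssim\eps_1\|v-\tilde v\|_X$. This proves uniqueness.

For existence, put $\rho=\|v_0\|_{X^{N+1}}$. On the ball $\|v\|_{X^N}\le2\rho$, define
\[
\Phi(v)=v_0+P_h^{-1}\big(\cF(v)-A_hv_0\big).
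\]
Its fixed points solve \eqref{fp}. By Proposition \ref{propZ}, Lemma \ref{lemF} and Lemma \ref{lemprod}(2), we have $\|\Phi(v)-v_0\|_{X^N}\lesssim\rho^2$. So $\Phi$ preserves the ball. Next,
\[
\Phi(v)-\Phi(\tilde v)=P_h^{-1}\big(\cF(v)-\cF(\tilde v)-A_{h-\tilde h}\Phi(\tilde v)\big).
\]
As above, this shows that $\Phi$ is a contraction in the $X$ norm. The ball is weakly compact in $X^N$, so it is complete in the $X$ norm. Thus $\Phi$ has a fixed point.

For solutions with two different data,
\[
v-\tilde v=v_0-\tilde v_0+P_h^{-1}\big(\cF(v)-\cF(\tilde v)-A_{h-\tilde h}\tilde v-A_h(v_0-\tilde v_0)\big).
\]
The same estimates give the Lipschitz bound.
\end{proof}

\begin{theorem}\label{thmein}
Let $v_0\in\cD^{N+1}$ be small enough, and let $v$ be the solution given by Theorem \ref{thmfix}. Then $\dv v=0$, and the metric defined by $h=\re v$ is Ricci-flat.
\end{theorem}

\begin{proof}
By \eqref{Fdef}, $\dv\cF(v)=[\dv,A_h]v$. Applying $\dv$ to \eqref{fp}, we find that $W=\dv v$ satisfies
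\[
W=-GA_hW .
\]
Proposition \ref{propinv} gives $W=0$. In particular $\dv h=0$, so \eqref{reduced} applies.

We now have $K[\dv,A_h]v=(1-\Pi)A_hv$. Apply $\Box$ to \eqref{fp} to get
\begin{equation}\label{proj}
\Box v=-\Pi\big(A_hv+\cN(v)\big).
\end{equation}
Taking real parts and using \eqref{reduced}, we obtain
\[
\cE=(1-\Pi)(A_hh+\mathsf B).
\]
By Lemma \ref{lemprod}, $A_hh+\mathsf B\in Y\subset L^2$. Hence $\cE\in L^2$ and $\Pi\cE=0$, that is, $\cE=K\dv\cE$.

On the other hand, the contracted Bianchi identity reads
\[
\p_\alpha\cE^{\alpha\beta}=\Gamma^\lambda_{\lambda\alpha}\cE^{\alpha\beta}-\Gamma^\beta_{\alpha\lambda}\cE^{\alpha\lambda}.
\]
By \eqref{pt}, $|x|\,|\Gamma|\lesssim\|h\|_{X^N}$. The dual form of Hardy's inequality now gives
\[
\|\cE\|_{L^2}\lesssim\big\||D|^{-1}\dv\cE\big\|_{L^2}\lesssim\big\||x|\dv\cE\big\|_{L^2}\lesssim\|h\|_{X^N}\|\cE\|_{L^2}.
\]
Since $h$ is small, $\cE=0$. As $n\ne2$, this is equivalent to \eqref{EE}.
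\end{proof}

Together with \eqref{pt}, these two theorems prove Theorem \ref{main}(1).

\subsection{Smoothness}\label{secsmooth}

Higher derivatives produce first-order terms with large coefficients. Proposition \ref{propdoi} allows these, provided they are complex-linear.

\begin{theorem}\label{thmsmooth}
In Theorem \ref{thmein}, suppose also that $\p v_0\in H^{m,-\sigma}$ for all $m$. Then $\p v\in H^{m,-\sigma}$ for all $m$. In particular, $g$ is smooth.
\end{theorem}

\begin{proof}
The claim holds for $m=N$. Assume it for some $m\ge N$.

Put $\cH^k=H^{k,-\sigma}\cap r^{-2\sigma}L^\infty$. Apply the Gagliardo--Nirenberg product estimate on each unit cube and sum with the weights. This shows that
\begin{equation}\label{GN}
a,b\in\cH^k,\quad|\alpha|+|\beta|\le k\quad\Longrightarrow\quad\p^\alpha a\,\p^\beta b\in H^{0,\sigma}.
\end{equation}
By \eqref{pt} and the induction hypothesis, $\p v\in\cH^m$ and $\p^2v\in\cH^{m-1}$. Let $c$ be smooth. Induction on the number of derivatives, using \eqref{GN}, gives $c(h)\p h\in\cH^m$ and $\p(c(h)\p h)\in\cH^{m-1}$. We draw three consequences.
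\begin{enumerate}
\item[(a)] The tensors $\mathsf B$ and $\mathsf B_j$ belong to $H^{m,\sigma}$.
\item[(b)] By \eqref{proj} and \eqref{Nalt}, $\Box v\in H^{m-1,\sigma}$.
\item[(c)] In the Leibniz expansion of $m$ derivatives of $c(h)\,\p h\,\p^2v$, every term lies in $H^{0,\sigma}$, except possibly the one in which all $m$ derivatives fall on $v$.
\end{enumerate}

Since $\dv h=0$, we have $P_h=\Box+h^{\mu\nu}\p_\mu\p_\nu$, and the equation reads
\[
P_hv=K\big(\p_\alpha h^{\mu\nu}\,\p_\mu\p_\nu v^{\alpha\,\cdot}\big)-\Pi\cN(v).
\]
Apply $\p^\beta$ with $|\beta|=m+1$, and use \eqref{Nalt}. Each of $\p^\beta K$, $\p^\beta\Pi T_j$ and $\p^\beta\Pi(1-\Delta)^{-1}$ is a multiplier in $\cM$ composed with $m$ derivatives. The commutator $[\p^\beta,P_h]v$ is a sum of Leibniz terms of the kind in (c).

Let $V=(\p^\alpha v)_{|\alpha|=m+2}$, which lies in $H^{-1,-\sigma}$. By (a) and (c),
\[
P_h\p^\beta v=\sum_lm_l(D)\,b_lV\quad\text{modulo }H^{0,\sigma}.
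\]
Here $m_l(D)\in\cM$, and the entries of $b_l$ have the form $c(h)\p h$, so that $[b_l]_{k_0}<\infty$. This expression is complex-linear in $V$.

Differentiate once more. The operators $\p\chi(D)m_l(D)$ map $H^{-1,\sigma}$ to $H^{0,\sigma}$, and the operators $\p(1-\chi(D))m_l(D)$ have symbols in $S^1_0$. Therefore
\[
(P_h+\cB)V\in H^{-1,\sigma},
\]
with $\cB$ as in Proposition \ref{propdoi}.

Let $V_0=(\p^\alpha v_0)_{|\alpha|=m+2}$. Since $\Box v_0=0$, we have $(P_h+\cB)V_0=(A_h+\cB)V_0\in H^{0,\sigma}$. By (b) and the identity $v-v_0=G\Box v$, the vector $U=V-V_0$ satisfies condition (i) of Proposition \ref{propdoi}. Hence $U\in H^{0,-\sigma}$, and so $\p v\in H^{m+1,-\sigma}$.
\end{proof}

\subsection{The converse}\label{secconv}

\begin{proposition}\label{propconv}
Let $h$ be real and small in $X^N$, with $\dv h=0$, and suppose that $g$ is Ricci-flat. Put $v_0=h-G\Box h$. Then $v=h$ solves \eqref{fp}. If $h$ is small in $X^{N+2}$, then $v_0\in\cD^{N+1}$ and $\|v_0\|_{X^{N+1}}\lesssim\|h\|_{X^{N+2}}$.
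\end{proposition}

\begin{proof}
By \eqref{reduced}, $\Box h=-(A_hh+\mathsf B)\in Y$. This tensor is divergence-free, so it is fixed by $\Pi$. Since $h$ is real, $\cN(h)=\mathsf B$. Therefore
\[
\cF(h)-A_hh=-\Pi(A_hh+\mathsf B)=\Box h,
\]
which gives \eqref{fp}. The equations $\Box v_0=0$ and $\dv v_0=0$ follow from Proposition \ref{propflat}. Finally, Lemma \ref{lemprod} with $N+2$ in place of $N$ gives $\|\Box h\|_{Y^{N+1}}\lesssim\|h\|^2_{X^{N+2}}$. The bound on $v_0$ follows from Proposition \ref{propflat}.
\end{proof}

Parts (3) and (4) of Theorem \ref{main} now follow from the uniqueness statement in Theorem \ref{thmfix}. This completes the proof of Theorem \ref{main}.

\begin{remark}
Part (4) says that $h\mapsto h-G\Box h$ is a right inverse of the solution map $v_0\mapsto h$. The solution map itself is not injective. For example, every small purely imaginary datum gives $h=0$.
\end{remark}

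\section{Applications of the existence theorem}\label{secapp}

In this section, $g$ is one of the metrics of Theorem \ref{main}(1), with $\eps$ small enough.

\subsection{Geodesics and the wave operator}

\begin{proposition}\label{propgeo}
Every non-constant maximal geodesic $x(t)$ is defined on $\R$ and satisfies
\[
|\dot x(t)-\dot x(0)|\le\tfrac12|\dot x(0)| .
\]
In particular, it is injective and tends to infinity as $t\to\pm\infty$.
\end{proposition}

\begin{proof}
By \eqref{pt}, $|\ddot x|\le C\eps r^{-2\sigma}|\dot x|^2$. Using the Euclidean scalar product and \eqref{convex}, we get
\[
\frac d{dt}\,\frac{\nabla\varphi\cdot\dot x}{|\dot x|}\ge(2\delta-C'\eps)\,r^{-2\sigma}|\dot x|\ge\delta r^{-2\sigma}|\dot x| .
\]
The quotient on the left lies in $[-2,2]$, so $\int r^{-2\sigma}|\dot x|\,dt\le4/\delta$. Consequently, $\log|\dot x|$ has total variation $O(\eps)$, and $\int|\ddot x|\,dt\lesssim\eps|\dot x(0)|$. This proves the velocity bound, and the other claims follow from it.
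\end{proof}

\begin{proposition}\label{propesa}
The operator $\Box_g=|\det g|^{-1/2}P_h$ is essentially self-adjoint on $C_c^\infty(\R^n)$ in $L^2(d\mathrm{vol}_g)$.
\end{proposition}

\begin{proof}
Put $\mathsf j=|\det g|^{1/2}$. Since $\Box_g$ is real, it suffices to show that $\psi=0$ whenever $\psi\in L^2$ and $(P_h+i\mathsf j)\psi=0$. The vector $U=\p\psi$ lies in $H^{-1,0}$ and satisfies
\[
(P_h+i)U_l+\p_\mu(\p_lh^{\mu\nu}U_\nu)+i(\mathsf j-1)U_l=-i(\p_l\mathsf j)\psi\in H^{0,\sigma}.
\]
By Proposition \ref{propdoi}(ii), $\p\psi\in H^{0,-\sigma}$. Now test the equation against $\chi(x/\rho)\bar\psi$ and take imaginary parts. This gives
\[
\Big|\int\chi(x/\rho)\,\mathsf j\,|\psi|^2dx\Big|\lesssim\rho^{\sigma-1}\|\p\psi\|_{0,-\sigma}\|\psi\|_{L^2}.
\]
Since $\sigma<1$, letting $\rho\to\infty$ shows that $\psi=0$.
\end{proof}

\subsection{Ricci-flat metrics with full holonomy}\label{sechol}

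For a real symmetric Schwartz tensor $\phi$, put
\begin{equation}\label{data}
v_0=\im\,G\Pi\phi .
\end{equation}
By Lemma \ref{lemw} and Proposition \ref{propflat}, $v_0\in\cD^k$ for all $k$. Its Fourier transform is $-\pi\,\delta_0(Q(\xi))\,\Pi(\xi)\hat\phi(\xi)$, where $\delta_0$ is the Dirac measure. Thus $v_0$ is a superposition of transverse plane waves.

\begin{proposition}\label{prophol}
There is a real $v_0\in\bigcap_k\cD^k$ such that, for all small $s\ne0$, the smooth Ricci-flat metric $g_s$ with datum $sv_0$ has holonomy group $SO_0(p,q)$.
\end{proposition}

\begin{proof}
By Theorem \ref{main}(1), for real $v_0\in\bigcap_k\cD^k$ the curvature of $g_s$ at the origin is $s\,\mathcal W(v_0)+O(s^2)$. Here $\mathcal W(v_0)$ is the linearized curvature, which is an algebraic Weyl tensor. The range of the linear map $\mathcal W$ is invariant under $O(p,q)$.

This range is non-zero. To see this, take a null covector $\xi_0\ne0$ and orthonormal vectors $e_1,e_2$ annihilated by it. The tensor $e=e_1\otimes e_2+e_2\otimes e_1$ is trace-free and fixed by $\Pi(\xi_0)$. The plane wave $e\cos(x\cdot\xi_0)$ has non-zero linearized curvature at the origin. In \eqref{data}, let $\hat\phi$ be $e$ times an even non-negative bump function concentrated near $\pm\xi_0$. If the bump is narrow enough, then $\mathcal W(v_0)\ne0$.

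The space of Weyl tensors is irreducible under $O(p,q)$ \cite[Thm.~1.114]{Besse}. Hence $\mathcal W$ is onto. In an orthonormal basis, consider the curvature operator $e_i\wedge e_j\mapsto\lambda_{ij}\,e_i\wedge e_j$, where for $i\ne j$
\[
\lambda_{ij}=-\tfrac{n-3}2\quad\text{if }i-j\equiv\pm1\pmod n,\qquad\lambda_{ij}=1\quad\text{otherwise}.
\]
It is a Weyl tensor because $\sum_{j\ne i}\lambda_{ij}=0$, and it is invertible on $\Lambda^2\R^n$. Choose $v_0$ so that $\mathcal W(v_0)$ equals this tensor. For small $s\ne0$, the curvature operator of $g_s$ at the origin is then invertible. Its image lies in the holonomy algebra, which is therefore all of $\mathfrak{so}(p,q)$. Since $\R^n$ is simply connected, the holonomy group is connected.
\end{proof}

\begin{remark}[The four-dimensional case]\label{rem4}
The assumption $n\ge5$ enters through the last inequality in \eqref{pt}. It makes the perturbation of the metric integrable along null lines. For $n=4$, radiation decays only like $r^{-1}$, so this integrability fails. The null structure of the Einstein equations would then have to be used, as in \cite{CK,LR}. We do not prove the analogue of Theorem \ref{main} in signature $(2,2)$.
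\end{remark}

\end{document}
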